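\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,fullpage}

\newtheorem{Lemma}{Lemma}
\newtheorem{Theorem}{Theorem}
\newtheorem{Proposition}{Proposition}
\newtheorem{Corollary}{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\fB}{\mathfrak{B}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title{Wilson's Operator Product Expansion for the Critical Long-Range Ising Model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We derive Wilson's operator product expansion, to all orders, from a critical lattice model, using neither an exact solution nor a small parameter. The model is the Ising ferromagnet on $\Z^d$ with couplings $|x-y|^{-d-\alpha}$. The result is unconditional for $0<\alpha<1$, and thus covers Dyson's chain in the whole range where its transition is continuous. For $\alpha\ge 1$ it holds under one estimate on two-point functions, which defines the effectively long-range regime. For every self-similar scaling limit, and for almost every scaling limit in general, we construct a family of local fields which contains the spin, has finitely many members below each scaling dimension, and is closed under the expansion. The remainders obey the factorized nearest neighbor bounds conjectured by Abdesselam. The main step is to show that the renormalization group acts on quasi-local observables by compact operators. As applications, all fields of dimension below $d/2$ exist as random distributions, and any conformally covariant limit has a discrete spectrum of finite multiplicity.
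\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

\subsection{The problem of deriving the operator product expansion}

The operator product expansion (OPE) of Wilson~\cite{Wi} says that, inside correlation functions,
\[
\cO_A(y)\cO_B(x)=\sum_{[C]\le\Delta}\cC_{AB}^C(y-x)\,\cO_C(x)+o\big(|y-x|^{\Delta-[A]-[B]}\big)\qquad(y\to x).
\]
Here $[C]$ is the scaling dimension of the field $\cO_C$, and the sum is finite for each $\Delta$. Abdesselam~\cite{Ab} isolated a quantitative version, the enhanced factorized nearest neighbor bound (EFNNB), and showed that it allows one to multiply random distributions. He proved the bound for the fractional Gaussian field and conjectured it for all reasonable quantum field theories with a gapped dimension spectrum~\cite[Conjecture 1]{Ab}.

For an interacting lattice model, the difficulty begins before any bound is written. Only the spin is given. One has to find the other fields and prove that finitely many suffice for any prescribed accuracy, without knowing their dimensions. We do this for the long-range Ising model, the lattice counterpart of the fractional $\phi^4$ theory which motivated~\cite{Ab}.

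\subsection{The model and its scaling limits}

Let $d\ge1$ and $0<\alpha<\min\{d,2\}$, and put
\[
[\phi]=\frac{d-\alpha}{2},\qquad \zeta=\frac{d+\alpha}{2}.
\]
The spins $\sigma_u=\pm1$, $u\in\Z^d$, have formal weight $\exp\sum_{\{u,v\}}J(u-v)\sigma_u\sigma_v$, where $J(u)=\beta_c|u|^{-d-\alpha}$ and $\beta_c$ is the critical inverse temperature. It is finite also for $d=1$~\cite{Dy}. Let $\langle\cdot\rangle$ be the infinite volume state with free boundary conditions, and $G(u)=\langle\sigma_0\sigma_u\rangle$. We use two classical facts, the infrared bound~\cite{FILS,AF} and the divergence of the susceptibility~\cite{ABF}:
\begin{equation}\label{IR}
\sum_{|u|\le r}G(u)\le Kr^{\alpha}\quad(r\ge1),\qquad\qquad \sum_uG(u)=\infty .
\end{equation}
The letters $K,c$ denote positive constants which may change from line to line.

Let ${\rm Conf}_n$ be the set of $n$-tuples of distinct points of $\R^d$. For a mesh $a>0$, set
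\[
S^a_n(x_1,\dots,x_n)=a^{-n[\phi]}\langle\sigma_{\lfloor x_1/a\rfloor}\cdots\sigma_{\lfloor x_n/a\rfloor}\rangle .
\]
A \emph{scaling limit} is a family $S=(S_n)$ such that, along some sequence $a\to0$, $S_n^a\to S_n$ locally uniformly on each ${\rm Conf}_n$. The set $\mathcal L$ of scaling limits carries this topology and the dilation flow $(\theta_\lambda S)_n(x)=\lambda^{n[\phi]}S_n(\lambda x)$. Fixed points of the flow are called \emph{self-similar}.

\subsection{The effectively long-range regime}

Let $p_\tau(x)=(2\pi\tau)^{-d/2}e^{-|x|^2/2\tau}$. For $u\ne0$ define the truncated couplings
\[
J_\rho(u)=\kappa^2\int_0^\rho\frac{dr}{r}\ r^{-\alpha}p_{4r^2}(u),
\]
with $\kappa>0$ chosen so that $J_\infty=J$. Let $G_\rho$ be the free boundary two-point function for $J_\rho$. Since $\sup J_\rho/J<1$, this model is subcritical and $\chi_\rho=\sum_uG_\rho(u)$ is finite~\cite{ABF}. The \emph{correlation length condition} is
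\begin{equation}\label{CL}
\frac1{\chi_\rho}\sum_u|u|\,G_\rho(u)\le K\rho\qquad(\rho\ge1).\tag{CL}
\end{equation}
It says that removing the bonds longer than $\rho$ is felt at scale $\rho$. Hutchcroft~\cite{Hu} introduced this condition for percolation, with all moments in place of the first, as the definition of the effectively long-range regime. That regime is expected to extend up to Sak's crossover~\cite{Sak}, which is $\alpha=7/4$ for $d=2$ and $\alpha\approx1.96$ for $d=3$.

\subsection{OPE structures and factorized bounds}\label{defs}

We use the framework of~\cite[\S1]{Ab} in translation invariant form. An \emph{OPE structure with gapped spectrum} consists of the following data.
\begin{itemize}
\item A countable set $\mathcal A$ of labels with dimensions $[A]\ge0$, such that $\{A:[A]\le\Delta\}$ is finite for all $\Delta$. It contains a label $\one$ of dimension $0$.
\item Smooth translation invariant functions $\langle\cO_{A_1}(x_1)\cdots\cO_{A_n}(x_n)\rangle$ on ${\rm Conf}_n$. They are symmetric in the pairs $(A_i,x_i)$, a factor $\cO_\one$ can be erased, and the empty correlation is $1$.
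\item Smooth functions $\cC_{AB}^C$ on $\R^d\setminus\{0\}$ with $|\cC_{AB}^C(v)|\le K|v|^{[C]-[A]-[B]-\epsilon}$ for every $\epsilon>0$, where $K$ depends on $\epsilon$ and the labels.
\end{itemize}

Split $\{1,\dots,n\}$ into sets $I_1,I_2,I_3$. Take $(x_1,\dots,x_n)\in{\rm Conf}_n$ and, for $i\in I_1\cup I_2$, points $y_i$ with $0<|y_i-x_i|\le\frac13\min_{j\ne i}|x_i-x_j|$. Write
\[
r_i=\min\Big\{1,\min_{j\ne i}|x_i-x_j|\Big\},\qquad \ell_i=\min\{1,|y_i-x_i|\}.
\]
Given labels $A_i,B_i$ and cutoffs $\Delta_i\ge0$, put
\[
{\rm OPE}_i=\cO_{A_i}(y_i)\cO_{B_i}(x_i)-\sum_{[C]\le\Delta_i}\cC_{A_iB_i}^C(y_i-x_i)\cO_C(x_i).
\]
Let $\gamma\in(0,1]$ be such that no interval $(\Delta_i,\Delta_i+\gamma]$ contains a dimension. We say that the \emph{EFNNB} holds if, for all these choices and all $\epsilon>0$,
\begin{multline}\label{EFNNB}
\Big|\Big\langle\prod_{i\in I_1}{\rm OPE}_i\prod_{i\in I_2}\big(\cO_{B_i}(y_i)-\cO_{B_i}(x_i)\big)\prod_{i\in I_3}\cO_{B_i}(x_i)\Big\rangle\Big|\\
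\le K\prod_{i\in I_1}\frac{\ell_i^{\,\Delta_i+\gamma-[A_i]-[B_i]}}{r_i^{\,\Delta_i+\gamma+\epsilon}}\ \prod_{i\in I_2}\frac{\ell_i^{\,\gamma}}{r_i^{\,[B_i]+\gamma+\epsilon}}\ \prod_{i\in I_3}\frac1{r_i^{\,[B_i]+\epsilon}},
\end{multline}
with $K$ independent of the points. This implies the bound of~\cite[\S1.7]{Ab}, whose polynomial weights at infinity absorb our truncation of distances at $1$.

\subsection{Statement of results}

\begin{Theorem}\label{main}
Assume $\alpha<1$ or, more generally, that \eqref{CL} holds.
\begin{enumerate}
\item Every sequence $a\to0$ has a subsequence along which $S^a$ converges. The set $\mathcal L$ is compact, and $S_2\not\equiv0$ for each $S\in\mathcal L$.
\item Let $\nu$ be any ergodic probability measure for the dilation flow on $\mathcal L$. For $\nu$-almost every $S$ there is an OPE structure with gapped spectrum which satisfies the EFNNB and has a label $\phi$, of dimension $(d-\alpha)/2$, such that
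\[
\langle\cO_\phi(x_1)\cdots\cO_\phi(x_n)\rangle=S_n(x_1,\dots,x_n)\qquad\text{for all }n.
\]
\item In particular, such a structure exists for every self-similar $S\in\mathcal L$.
\end{enumerate}
\end{Theorem}

Ergodic measures exist by Part (1). If $S^a$ converges as $a\to0$, as expected, then the limit is self-similar and Part (3) applies to it.

\begin{Corollary}\label{incarnation}
In the structures of Theorem~\ref{main}, the fields with $[A]<d/2$ can be realized jointly as random tempered distributions whose moments are the integrals of their pointwise correlations.
\end{Corollary}

\begin{Corollary}\label{conformal}
Under the hypothesis of Theorem~\ref{main}, let $S\in\mathcal L$ be M\"obius covariant with weight $[\phi]$. Then the generator of dilations in radial quantization has pure point spectrum, with finite multiplicities and no finite accumulation point.
\end{Corollary}

We do not prove uniqueness, conformal invariance or non-Gaussianity of the limit. Nor do we verify \eqref{CL} for $\alpha\ge1$, so the interacting cases in $d=2,3$ remain conditional. Some of our fields may have vanishing correlations at distinct points. They are harmless and we keep them.

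\subsection{Wider context and structure of the article}

\subsubsection{Relation to other work}

The critical behavior is mean-field for $\alpha<d/2$~\cite{AF,Pa}. Above this value it is predicted to be non-Gaussian~\cite{FMN} and conformal~\cite{PRRZ}. For the chain with $1/2<\alpha<1$, no exact solution is known and the available expansions are controlled only near the endpoints~\cite{BLMV}.

Rigorous OPEs have come from exact structure, as for the planar Ising model~\cite{CHI} and Liouville theory~\cite{GKRV}, or have been established order by order in perturbation theory~\cite{HHK}. Bostelmann~\cite{Bo} derived an OPE in the axiomatic setting from an assumed phase space condition. Our Proposition~\ref{compact} plays a similar role, and is proved for the model. Near the upper critical dimension, renormalization group (RG) methods have produced a long-range fixed point~\cite{BMS}, the critical two-point function~\cite{LSW}, and a composite field in hierarchical~\cite{ACG} and fermionic~\cite{GMRS} models. Hutchcroft's theory of long-range percolation~\cite{Hu} needs no small parameter and determines connection probabilities up to constants. We know of no earlier proof of a gapped spectrum or of an all-order OPE at a strongly coupled critical point without exact solvability.

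\subsubsection{Where the methods came from}

We observe the spins through Gaussian noise at finer and finer resolutions. This is stochastic localization~\cite{El,EM}, or equivalently the Polchinski flow~\cite{BBD}. Conditionally on the observations down to scale $\rho$, the model has couplings $J_\rho$ and an external field. The Ding--Song--Sun inequality~\cite{DSS} bounds its covariances uniformly in this field. Bauerschmidt and Dagallier~\cite{BD} used this combination to prove log-Sobolev inequalities. With a truncation of Hutchcroft's type, the bounds are invariant under scaling, and the RG becomes a stochastic heat equation with a uniformly Lipschitz drift.

A control argument in the spirit of Hairer and Mattingly~\cite{HM} then shows that the transition operators of this equation are compact on quasi-local observables. Physicists define scaling fields as eigenvectors of the linearized RG~\cite{We}. Since no fixed point is known to exist, we use Oseledets subspaces, and the dimensions come from Lyapunov exponents.

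\subsubsection{Structure of the article}

Section~\ref{warm} treats the truncated model and proves \eqref{CL} for $\alpha<1$. In \S\ref{flow} we derive the stochastic heat equation. The core is \S\ref{estimates}, which contains the compactness and factorization estimates. The theorem is proved in \S\ref{proof} and the corollaries in \S\ref{apps}.

\section{A warm-up: the truncated model}\label{warm}

\begin{Proposition}\label{trunc}
One has $\chi_\rho\ge c\rho^\alpha$ for $\rho\ge1$. Condition \eqref{CL} is equivalent to
\begin{equation}\label{exp}
\sum_ue^{c|u|/\rho}\,G_\rho(u)\le K\rho^\alpha\qquad(\rho\ge1),
\end{equation}
and it holds if $\alpha<1$.
\end{Proposition}

\noindent{\bf Proof:}
Let $g_\rho(u,x)$ be the two-point function for $J_\rho$ in a finite box with free boundary conditions. It increases with the box to $G_\rho(x-u)\le G(x-u)$. The inequalities of Lebowitz~\cite{Le} and Simon~\cite{Si} give
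\begin{align}
\rho\,\partial_\rho g_\rho(u,x)&\le\kappa^2\rho^{-\alpha}\sum_{v,w}g_\rho(u,v)\,p_{4\rho^2}(w-v)\,g_\rho(w,x),\label{leb}\\
g_\rho(u,x)&\le\sum_{v\in U,\,w\notin U}g_\rho(u,v)J_\rho(w-v)g_\rho(w,x)\qquad(u\in U,\ x\notin U).\label{simon}
\end{align}
By \eqref{leb}, $\bar\chi_\rho=\max_u\sum_xg_\rho(u,x)$ satisfies $1/\bar\chi_\rho\le1/\bar\chi_\infty+K\rho^{-\alpha}$. Letting the box grow and using \eqref{IR} gives $\chi_\rho\ge c\rho^\alpha$. Consequently \eqref{exp} implies \eqref{CL}.

Assume \eqref{CL}. Half of $\chi_\rho$ then comes from $|u|\le2K\rho$, so \eqref{IR} gives
\begin{equation}\label{first}
\sum_u(1+|u|/\rho)\,G_\rho(u)\le K\rho^\alpha .
\end{equation}
Fix $\rho_0\le1$ with $\sum_ue^{|u|}J_{\rho_0}(u)\le\frac12$. By monotonicity, \eqref{first} extends to $\rho\ge\rho_0$. For small $\delta>0$ put
\[
f(\rho)=\rho^{-\alpha}\max_u\sum_x\big(e^{\delta|x-u|/\rho}-1\big)g_\rho(u,x).
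\]
Inequality \eqref{simon} with $U=\{u\}$ gives $\sum_xe^{|x-u|}g_{\rho_0}(u,x)\le2$, whence $f(\rho_0)\le K\delta$. By \eqref{leb}, \eqref{first} and the triangle inequality in the exponent, differentiating $g_\rho$ contributes at most $K_1(f+f^2+\delta)$ to $\rho f'$. Differentiating the weight $e^t-1$, where $t=\delta|x-u|/\rho$, produces $-te^t$. For any $q>0$ this is at most $-q(e^t-1)+qe^qt$. Taking $q=K_1+2$ and using \eqref{first} again, we obtain almost everywhere
\[
\rho f'\le-2f+K_1f^2+K_2\delta .
\]
For small $\delta$, the function $f$ therefore never reaches $1/K_1$, whatever the box. This proves \eqref{exp}.

Finally let $\alpha<1$. Since $J_\rho(z)\le K|z|^{-d-\alpha}e^{-|z|/\rho}$, we have $\sum_z|z|J_\rho(z)e^{|z|/2\rho}\le K\rho^{1-\alpha}$. For $k\ge1$ let $\lambda=1/(2k\rho)$ and
\[
q(R)=\sum_{|v|\le R<|w|}G(v)J_\rho(w-v)e^{\lambda|w|}.
\]
A pair $(v,w)$ contributes for a set of $R$ of length at most $|w-v|$. The average of $q$ over $[k\rho,2k\rho]$ is thus at most $K(k\rho)^{\alpha-1}\rho^{1-\alpha}=Kk^{\alpha-1}$. Fix $k$ large and pick $R$ in this interval with $q(R)\le\frac12$. By \eqref{simon} for balls of radius $R$, the quantity $\Sigma=\max_u\sum_xe^{\lambda|x-u|}g_\rho(u,x)$ satisfies $\Sigma\le K\rho^\alpha+\Sigma/2$. This gives \eqref{exp}. \qed

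\section{From spins to a stochastic heat equation}\label{flow}

From now on we assume \eqref{exp}.

\subsection{Kernels and conditional states}

Let $\omega$ be the probability density proportional to $e^{-|x|^{1/2}}$, and $\omega_r(x)=r^{-d}\omega(x/r)$. Since $\sqrt{s+t}\le\sqrt s+\frac12\sqrt t$ for $t\le s$, one has $\omega(x+y)\le e^{|y|^{1/2}}\omega(x)$ and
\begin{equation}\label{kernels}
\begin{gathered}
\omega_r*\omega_R\le K\omega_R\quad(r\le R),\qquad p_\tau*\omega_R\le K_k\,\omega_R\quad(\tau\le kR^2),\\
p_\tau\le K_k\,\omega_R\quad(R^2/k\le\tau\le kR^2).
\end{gathered}
\end{equation}
The second bound also holds for Riemann sums of mesh at most $\sqrt\tau$. All these convolutions act boundedly on $\cE=L^1(\R^d,(1+|x|)^{-d-1}dx)$.

In a finite ferromagnet with an arbitrary external field, the covariance of two spins is at most their two-point function at zero field~\cite[Corollary 1.3]{DSS}. Together with the FKG inequality, this gives
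\begin{equation}\label{dss}
0\le{\rm Cov}(\sigma_u,\sigma_v)\le G_\rho(u-v)
\end{equation}
for the couplings $J_\rho$, in any box $\Lambda$ and any field $h$. Boundary conditions thus change the mean of $\sigma_u$ by at most $2\sum_{v\in\Lambda,w\notin\Lambda}G_\rho(u-v)J_\rho(v-w)$, which tends to $0$ as $\Lambda$ grows. Hence there is a unique Gibbs state $\langle\cdot\rangle_h$ for every $h$. Integrating \eqref{dss} once or twice gives
\begin{equation}\label{lip0}
|\langle\sigma_u\rangle_h-\langle\sigma_u\rangle_{h'}|\le(G_\rho*|h-h'|)(u),\qquad
\log\big\langle e^{\sigma(f)-\langle\sigma(f)\rangle_h}\big\rangle_h\le\tfrac12\sum_{u,v}|f_u|G(u-v)|f_v|,
\end{equation}
where $\sigma(f)=\sum f_u\sigma_u$. The second bound also holds in the critical state.

For $\rho\ge1$ and $X\in\cE$, let $\langle\cdot\rangle_{\rho,X}$ be the state with couplings $J_\rho$ and field $h_u=\kappa\rho^{-\zeta}(p_{\rho^2}*X)(u)$. For $r\ge a$, define the rescaled magnetization and the associated drift by
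\[
m^a_r(X)(x)=(r/a)^{[\phi]}\langle\sigma_0\rangle_{r/a,\,X(x+a\,\cdot)},\qquad
b_r(X)(x)=\kappa\sum_{u\in a\Z^d}a^d\,p_{2r^2}(x-u)\,m^a_r(X)(u).
\]
Both are increasing in $X$ and vanish at $X=0$. Since $[\phi]-\zeta=-\alpha$, the bounds \eqref{exp}, \eqref{kernels} and \eqref{lip0} give, for $m=m^a$ and uniformly in $a$ and $r$,
\begin{equation}\label{lip}
|m_r(X)-m_r(X')|+|b_r(X)-b_r(X')|\le K\,\omega_r*|X-X'| .
\end{equation}

Let $\eta$ be a white noise on $\R^d\times(0,\infty)$ with respect to $dx\,dr/r$. Our basic equation, in which the scale decreases as time goes on, is
\begin{equation}\label{SHE}
X_\rho=\Big(\frac\rho R\Big)^{\zeta}p_{R^2-\rho^2}*X_R+\int_\rho^R\Big(\frac\rho r\Big)^{\zeta}p_{2r^2-\rho^2}*\Big(b_r(X_r)\frac{dr}r+r^{d/2}d\eta_r\Big).
\end{equation}
The noise term is a continuous Gaussian process in $\cE$ with uniformly bounded pointwise variance. By \eqref{lip}, Picard iteration gives a unique solution for each initial condition $X_R=X\in\cE$. It is Markov and increasing in $X$. We write $\E_{R,X}$ for its expectation. The equation is covariant under simultaneous dilation of $x$, $r$ and $a$.

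\subsection{Observing the spins}

Take $a=1$. Let $\sigma$ have law $\langle\cdot\rangle_{R,X}$, or the critical law if $R=\infty$. With an independent white noise $\xi$, define the observation
\[
dZ_r=\sum_u\sigma_uk_u(\cdot,r)\frac{dr}r+d\xi_r,\qquad k_u(x,r)=\kappa r^{-\alpha/2}p_{2r^2}(x-u).
\]
For $1\le\rho\le R$ set
\begin{equation}\label{obs}
X_\rho=\Big(\frac\rho R\Big)^{\zeta}p_{R^2-\rho^2}*X+\int_\rho^R\Big(\frac\rho r\Big)^{\zeta}r^{d/2}\,p_{2r^2-\rho^2}*dZ_r ,
\end{equation}
where the first term is absent if $R=\infty$.

\begin{Lemma}\label{posterior}
The conditional law of $\sigma$ given the restriction of $Z$ to $\R^d\times(\rho,R)$ is $\langle\cdot\rangle_{\rho,X_\rho}$. The process \eqref{obs} solves \eqref{SHE} between any two finite scales, for a white noise $\eta$ whose increments are independent of the earlier observations.
\end{Lemma}

\noindent{\bf Proof:}
On $\R^d\times(\rho,R)$, the scalar product of $k_u$ and $k_v$ is $(J_R-J_\rho)(u-v)$ for $u\neq v$. Let $Z(k_u)$ be the integral of $k_u$ against $Z$ on this set, and $h$ the initial external field. By the Gibbs property and the Cameron--Martin formula, flipping $\sigma_u$ multiplies the joint law of $(\sigma,Z)$ by
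\[
\exp\Big(-2\sigma_u\Big[h_u+\sum_{v\ne u}J_R(u-v)\sigma_v\Big]\Big)\,
\exp\Big(-2\sigma_u\Big[Z(k_u)-\sum_{v\ne u}(J_R-J_\rho)(u-v)\sigma_v\Big]\Big).
\]
The conditional law is thus Gibbs for $J_\rho$ and the field $h_u+Z(k_u)=\kappa\rho^{-\zeta}(p_{\rho^2}*X_\rho)(u)$. Uniqueness gives the first claim. The conditional mean of the signal at scale $r$ is therefore $r^{-d/2}b_r(X_r)$. Tested against smooth functions of $x$, the process $d\eta_r=dZ_r-r^{-d/2}b_r(X_r)\,dr/r$ gives continuous martingales with the brackets of a white noise. L\'evy's characterization gives the second claim. \qed

\medskip
In particular, for $a\le\rho\le R$ and $x\in a\Z^d$, the magnetization $m=m^a$ satisfies
\begin{equation}\label{mart}
R^{-[\phi]}m_R(X)(x)=\E_{R,X}\big[\rho^{-[\phi]}m_\rho(X_\rho)(x)\big].
\end{equation}

\subsection{Continuum systems}\label{systems}

The functions $(r,X)\mapsto m^a_r(X)(0)$ are pointwise bounded and equicontinuous on $(0,\infty)\times\cE$, where defined. In $X$ this is \eqref{lip}. In $r$ it follows from \eqref{mart}, because \eqref{SHE} gives $\E_{R,X}\|X_\rho-X\|_\cE\to0$ as $\rho/R\to1$, uniformly in $a$ and locally uniformly in $R$. By Arzel\`a--Ascoli, every sequence $a\to0$ has a subsequence along which $m^a$ converges pointwise. The set $\Omega$ of limits is compact and metrizable. It carries the continuous flow $(\theta_\lambda m)_r(X)(0)=m_{\lambda r}(X(\cdot/\lambda))(0)$, as $\theta_\lambda m^a=m^{a/\lambda}$.

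We assign to $m\in\Omega$ the mesh $a=0$ and the drift $b_r(X)=\kappa\,p_{2r^2}*m_r(X)$. A \emph{system} is either some $m^a$ or an element of $\Omega$. Scales are always at least the mesh. Suppose that systems with meshes tending to $0$ converge to $m\in\Omega$. Their drifts converge pointwise and, by \eqref{lip}, in $\cE$. By Gronwall's lemma, solutions with common initial condition and noise converge in $\cE$, almost surely and in mean. Thus \eqref{lip} and \eqref{mart} hold for $m\in\Omega$ and all $x$.

\begin{Lemma}\label{moments}
There is $K_0$ such that, for all systems, $\rho\le R/2$ and $\lambda\ge0$, the solutions started at scale $R$ from $X$ and $X'$ with the same noise satisfy
\begin{align}
\E|X_\rho(x)-X'_\rho(x)|&\le K_0(\rho/R)^{[\phi]}(\omega_R*|X-X'|)(x),\label{contr}\\
\E\,e^{\lambda|X_\rho(x)|}&\le2\exp\Big(K_0\lambda^2+K_0\lambda(\rho/R)^{[\phi]}(\omega_R*|X|)(x)\Big).\label{subg}
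\end{align}
\end{Lemma}

\noindent{\bf Proof:}
By scaling and Fatou's lemma we may take $a=1$. By \eqref{obs}, $X_\rho(x)$ is the sum of the heat flow of $X$, an independent centered Gaussian of bounded variance, and
\[
\sigma(f)=\kappa\rho^\zeta\int_\rho^R\frac{dr}r\ r^{-\alpha}\sum_up_{4r^2-\rho^2}(x-u)\sigma_u .
\]
Since $\zeta-\alpha=[\phi]$, \eqref{lip} and \eqref{kernels} bound $|\E X_\rho(x)-\E X'_\rho(x)|$ by the right side of \eqref{contr}. Both solutions lie between those started from $\min\{X,X'\}$ and $\max\{X,X'\}$, so \eqref{contr} follows. By \eqref{IR} and Minkowski's inequality,
\[
\Big(\sum_{u,v}f_uG(u-v)f_v\Big)^{1/2}\le K\rho^\zeta\int_\rho^\infty\frac{dr}r\ r^{-\alpha-[\phi]}\le K .
\]
Now \eqref{subg} follows from \eqref{lip0} and the bound on the mean with $X'=0$. \qed

\medskip
By Lemma~\ref{moments}, the solutions started from $0$ at scale $R$ converge in mean as $R\to\infty$, uniformly in the system. We call the limit the \emph{entire solution}. Its value $X_\rho$ is a function of the noise above scale $\rho$ and satisfies \eqref{subg} with $X=0$. On the lattice it is the process \eqref{obs} of the critical state, by \eqref{contr} and because $\E|X_R(x)|$ is bounded for that process.

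\section{The main estimates}\label{estimates}

\subsection{Observables and orbits}

Fix $L\ge4$ with $16K_0L^{-[\phi]}\le1$. From now on a \emph{scale} is an element of $L^\Z$. For a finite nonempty $P\subset\R^d$ put
\[
\omega_{\rho,P}=\sum_{x\in P}\omega_\rho(\cdot-x),\qquad |X|_{\rho,P}=\int\omega_{\rho,P}\,|X|,\qquad W_{\rho,P}(X)=\int\omega_{\rho,P}\,e^{|X|}\ge1 .
\]
Constants in this section may depend on $L$ and the cardinality of $P$, but not on its location, the scale or the system. Let $\cE_0$ consist of the $X$ with $e^{\lambda|X|}\in\cE$ for all $\lambda$. By \eqref{subg} and Jensen's inequality, solutions started in $\cE_0$ lie in it at each finer scale, and
\begin{equation}\label{W}
\E_{R,X}\,W_{\rho,P}(X_\rho)^{16}\le K\,W_{R,P}(X)\qquad(\rho<R).
\end{equation}
For the entire solution, each moment of $W_{\rho,P}(X_\rho)$ is uniformly bounded. For solutions started at scale $L\rho$ with the same noise, Gronwall's lemma gives the pathwise bound
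\begin{equation}\label{path}
|X_\rho-X'_\rho|_{\rho,P}\le K|X-X'|_{L\rho,P}.
\end{equation}

For $F:\cE_0\to\R$ define, with the indices $\rho,P$ understood,
\[
\|F\|^0=\sup_X\frac{|F(X)|}{W(X)},\qquad
\osc_\delta F=\sup_{|X-X'|_{\rho,P}\le\delta}\frac{|F(X)-F(X')|}{W(X)+W(X')},\qquad
\|F\|=\|F\|^0+\sup_{\delta>0}\frac{\osc_\delta F}{\sqrt\delta}.
\]
Note that $\osc_\delta F\le\|F\|^0$. Let $\fB_{\rho,P}$ be the Banach space with norm $\|\cdot\|$. This norm decreases when $P$ grows. If $P$ lies within distance $k\rho$ of $0$, it is equivalent to the norm of $\fB_{\rho,0}$, with constants depending on $k$.

The RG acts on observables by
\[
T_{\rho,R}F(X)=\E_{R,X}F(X_\rho).
\]
By \eqref{W} and \eqref{path} it maps $\fB_{\rho,P}$ to $\fB_{R,P}$, and it is uniformly bounded for $\|\cdot\|^0$. We write $T=T_{\rho,L\rho}$. An \emph{orbit} centered at $P$ is a family $F_\rho\in\fB_{\rho,P}$, over an interval of scales, with $F_{L\rho}=TF_\rho$. Then $F_\rho(X_\rho)$ is a martingale as $\rho$ decreases. An orbit is \emph{tempered} if it is defined at all scales and $\|F_\rho\|\le M\rho^{-N}$ for $\rho\le1$ and some $M,N$.

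\subsection{Compactness of the renormalization group}

\begin{Lemma}\label{smooth}
There is $K$ such that for every $\epsilon>0$ there is $K_\epsilon$ with
\[
\osc_\delta TF\le K\osc_{\epsilon\delta}F+K_\epsilon\,\delta\,\|F\|^0\qquad(\delta>0).
\]
\end{Lemma}

\noindent{\bf Proof:}
By scaling take $\rho=1$. Let $g=X'-X$ satisfy $|g|_{L,P}\le\delta$. We cancel the effect of $g$ near $P$ by shifting the noise. Far from $P$ we use that $\sup_{|y|\ge k}\omega_1(y)/\omega_L(y)\to0$ as $k\to\infty$.

Put $q=\int_1^L\frac{dr}r\,r^{-\zeta}p_{2r^2-1}$. We first find a function $v$ with
\begin{equation}\label{control}
|L^{-\zeta}p_{L^2-1}*g-q*v|_{1,P}\le\epsilon\delta/2,\qquad\|v\|_{L^1}+\|v\|_{L^2}\le K_\epsilon\delta .
\end{equation}
By \eqref{kernels}, the part of $g$ at distance more than $k$ from $P$ contributes at most $\epsilon\delta/4$ if $k=k(\epsilon)$ is large. The rest is a sum of $|P|$ functions, each supported in a ball of radius $k$ and of $L^1$ norm at most $K_\epsilon\delta$. Convolution with $p_{L^2-1}$ is compact from $L^1$ of a ball to $L^1(\R^d)$. The set $\{q*v:v\in C_c(\R^d)\}$ is dense in $L^1(\R^d)$, because $\widehat q>0$. A fine enough finite net taken from this set, translated to the points of $P$, yields \eqref{control}.

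Let $U$ be the $k'$-neighborhood of $P$, and $Y$ the solution started from $X$ at scale $L$. Let $Y'$ start from $X'$, with the same noise and with drift $b_r(Y'_r)+u_r$, where
\[
u_r=-v-\one_U\big(b_r(Y'_r)-b_r(Y_r)\big).
\]
The difference $Y'-Y$ has drift $\one_{U^c}(b_r(Y'_r)-b_r(Y_r))-v$. Gronwall's lemma gives $|Y'_r-Y_r|_{L,P}\le K_\epsilon\delta$, with a constant \emph{independent of $k'$}. Hence, by \eqref{lip} and \eqref{control},
\[
|Y'_1-Y_1|_{1,P}\le\frac{\epsilon\delta}2+K_\epsilon\delta\sup_{|y|\ge k'}\frac{\omega_1(y)}{\omega_L(y)}\le\epsilon\delta
\]
for a suitable $k'=k'(\epsilon)$. With this choice, \eqref{lip} gives the deterministic bound $\int_1^L\frac{dr}r\|u_r\|_{L^2}^2\le(K'_\epsilon\delta)^2$.

If $K'_\epsilon\delta>1$, the lemma follows from $\|TF\|^0\le K\|F\|^0$. Otherwise, Girsanov's theorem provides a density $\mathcal D$ under which $Y'$ solves \eqref{SHE}, with $\|\mathcal D-1\|_{L^2}\le2K'_\epsilon\delta\le2$. Then
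\[
TF(X')-TF(X)=\E\big[\mathcal D\,(F(Y'_1)-F(Y_1))\big]+\E\big[(\mathcal D-1)F(Y_1)\big].
\]
By \eqref{W}, $\E[\mathcal DW(Y'_1)]\le KW(X')$ and $\|W(Y_1)\|_{L^2}\le KW(X)$. The Cauchy--Schwarz inequality finishes the proof. \qed

\begin{Lemma}\label{orbit}
Let $R=L^ns$ and $N\ge0$. Let $F$ be an orbit with $\|F_s\|\le M(R/s)^N$ and $\|F_\rho\|^0\le M(R/\rho)^N$ for $s\le\rho\le R$. Then
\[
\osc_\delta F_R\le M\big(2^{-n}\sqrt\delta+K_N\delta\big),\qquad\|F_R\|\le K_NM .
\]
In particular, the operators $T_{s,R}:\fB_{s,P}\to\fB_{R,P}$ are uniformly bounded.
\end{Lemma}

\noindent{\bf Proof:}
Iterating Lemma~\ref{smooth} gives
\[
\osc_\delta F_R\le(K\sqrt\epsilon L^N)^nM\sqrt\delta+K_\epsilon ML^N\delta\sum_{j<n}(K\epsilon L^N)^j .
\]
Choose $\epsilon$ with $K\sqrt\epsilon L^N\le\frac12$. For the norm bound when $\delta\ge1$, use $\osc_\delta\le\|\cdot\|^0$. \qed

\begin{Proposition}\label{compact}
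The functions $T_{1,L}F$, where $F$ ranges over the unit ball of $\fB_{1,0}$ and the system ranges over $\Omega$, form a relatively compact subset of $\fB_{L,0}$.
\end{Proposition}

\noindent{\bf Proof:}
By Lemma~\ref{smooth}, $\osc_\delta TF=o(\sqrt\delta)$ as $\delta\to0$, uniformly on this set. It therefore suffices to prove total boundedness for $\|\cdot\|^0$. By \eqref{W}, $|TF|\le KW^{1/16}$, so we may restrict to a sublevel set $\{W_{L,0}\le M\}$. Gronwall's lemma improves \eqref{path} to $|X_1-X'_1|_{1,0}\le K\mathcal N(X-X')$, where
\[
\mathcal N(g)=|p_{L^2-1}*g|_{L,0}+\int_1^Ldr\ |p_{L^2-r^2}*g|_{L,0}.
\]
On the sublevel set, the functions $TF$ are thus uniformly bounded and uniformly H\"older for $\mathcal N$.

That set is bounded in $L^2(\omega_Ldx)$. If $g_k\to0$ weakly in this space, then $p_\tau*g_k$ tends to $0$ pointwise and stays bounded in it. So it tends to $0$ in $L^1(\omega_Ldx)$, and $\mathcal N(g_k)\to0$ by dominated convergence. The sublevel set is therefore totally bounded for $\mathcal N$, and Arzel\`a--Ascoli applies. \qed

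\subsection{Factorization}

\begin{Lemma}\label{resample}
Let two solutions agree at scale $L\rho$, and let their noises differ only by an independent resampling on $U\times[\rho,L\rho]$. For $s\le\rho$, $F\in\fB_{s,P}$ and $p\ge1$,
\[
\|F(X_s)-F(X'_s)\|_{L^p}\le K_p\,\|F\|\,\|W_{s,P}(X_s)\|_{L^{2p}}\exp\Big(-c_p\sqrt{\dist(P,U)/\rho}\Big).
\]
\end{Lemma}

\noindent{\bf Proof:}
Let $e(x)=\exp(-\frac12\sqrt{\dist(x,U)/L\rho})$. Convolution with $\omega_r$, $r\le L\rho$, or with $p_\tau$, $\tau\le2L^2\rho^2$, increases $e$ by at most a constant factor. Between the scales $L\rho$ and $\rho$, the noise terms in \eqref{SHE} differ at $x$ by a centered Gaussian of variance at most $Ke(x)^2$. Iterating \eqref{SHE} with \eqref{lip} gives $\E|X_\rho-X'_\rho|\le Ke$. By \eqref{contr} the same bound holds at every scale $s<\rho$. Hence $\E|X_s-X'_s|_{s,P}\le K\max_Pe$. Now apply H\"older's inequality to
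\[
|F(X)-F(X')|\le\|F\|\,\big(W(X)+W(X')\big)\min\{1,|X-X'|_{s,P}\}^{1/2}.
\]
\qed

\begin{Proposition}\label{factor}
For $1\le i\le n$, let $\rho_i\ge s$ be scales and $F^i$ orbits centered at $P_i$, with
\[
\|F^i_\rho\|\le M_i(\rho_i/\rho)^N\qquad(s\le\rho\le\rho_i).
\]
Whenever $\rho_i>s$, assume $\dist(P_i,P_j)\ge\rho_i$ for all $j\ne i$. Let $I(\rho)=\E\prod_iF^i_\rho(X_\rho)$, where $X$ is the entire solution. Then
\[
|I(s)|\le K\prod_iM_i,\qquad |I(s)-I(\rho)|\le\frac{K\rho}{\min_i\rho_i}\prod_iM_i\quad\Big(s\le\rho\le\min_i\rho_i\Big).
\]
The constant depends on $n$ and $N$, but not on the scales.
\end{Proposition}

\noindent{\bf Proof:}
Write $F^i_s(X_s)$ as a finite sum of terms $D^i_k$, $k\ge0$. Here $D^i_0=F^i_{\rho_i}(X_{\rho_i})$, and for $k\ge1$,
\[
D^i_k=F^i_\rho(X_\rho)-F^i_{L\rho}(X_{L\rho}),\qquad\rho=\rho_iL^{-k}.
\]
We have $\|D^i_k\|_{L^n}\le KM_iL^{Nk}$. We claim that, with $k=\max_jk_j$,
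\begin{equation}\label{claim}
\Big|\E\prod_jD^j_{k_j}\Big|\le K\,e^{-cL^{k/2}}\prod_jM_jL^{Nk_j}.
\end{equation}
For $k=0$ this is H\"older's inequality. Suppose $k=k_i\ge1$. Let $\rho=\rho_iL^{-k}$, and let $U$ be the $\rho_i/2$-neighborhood of $P_i$.

In all factors $j\ne i$, resample the noise on $U\times[\rho,L\rho]$. Observables at scales $\ge L\rho$ do not change, and the others are controlled by Lemma~\ref{resample}. The error is bounded by the right side of \eqref{claim}. The new factors are independent of the original noise on $U\times[\rho,L\rho]$, so we may average $D^i_k$ over that noise. Its average over the whole slab $\R^d\times[\rho,L\rho]$ is zero. By Jensen's inequality, the partial average is therefore no larger in $L^n$ than the change in $D^i_k$ under resampling on $U^c\times[\rho,L\rho]$. Lemma~\ref{resample} bounds this change, and \eqref{claim} follows.

Summing \eqref{claim} gives the first bound. Only terms with $L^k>\min_i\rho_i/\rho$ contribute to $I(s)-I(\rho)$, which gives the second. \qed

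\medskip
In the rest of this section $m\in\Omega$. For tempered orbits with disjoint centers, Proposition~\ref{factor} allows us to define
\[
\langle F^1\cdots F^n\rangle=\lim_{s\to0}\E\prod_iF^i_s(X_s).
\]
This is multilinear and symmetric, and the constant orbit $1$ can be erased from it.

\subsection{Products and derivatives}

\begin{Lemma}\label{product}
Let $F,H$ be tempered orbits centered at $P,P'$. Let $\ell\le\dist(P,P')$ be a scale such that $\|F_\rho\|,\|H_\rho\|\le(\ell/\rho)^N$ for $\rho\le\ell$. Then
\[
(F\diamond H)_\rho=\lim_{s\to0}T_{s,\rho}(F_sH_s)
\]
defines a tempered orbit centered at $P\cup P'$, with $\|(F\diamond H)_\rho\|\le K(\ell/\rho)^{2N}$ for $\rho\le\ell$. In any correlation, the two factors $F,H$ can be replaced by $F\diamond H$.
\end{Lemma}

\noindent{\bf Proof:}
The function $\Gamma_{L\rho}=T(F_\rho H_\rho)-F_{L\rho}H_{L\rho}$ is the covariance of $F_\rho(X_\rho)$ and $H_\rho(X_\rho)$ given $X_{L\rho}$. Let $U$ be the $\ell/2$-neighborhood of $P$. Resampling the noise outside $U$ in the first variable, and inside $U$ in the second, makes them independent. By Lemma~\ref{resample} and \eqref{W}, $\|\Gamma_\rho\|^0\le Ke^{-c\sqrt{\ell/\rho}}$ for $\rho\le\ell$, with center $P\cup P'$. In the identity
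\begin{equation}\label{tele}
T_{s,\rho}(F_sH_s)=F_\rho H_\rho+\sum_{s<r\le\rho}T_{r,\rho}\Gamma_r ,
\end{equation}
the sum thus converges for $\|\cdot\|^0$ as $s\to0$, with norm at most $Ke^{-c\sqrt{\ell/\rho}}$.

By \eqref{W} and \eqref{path}, $\|T(F_\rho H_\rho)\|\le K(\ell/\rho)^{2N}$. Applying $T$ to \eqref{tele}, we see that the orbit $(T_{s,\rho}(F_sH_s))_{\rho\ge Ls}$ satisfies the hypotheses of Lemma~\ref{orbit}, with exponent $2N$ and uniformly in $s$. This gives the norm bound, which passes to the limit. The last assertion follows from H\"older's inequality, because $\|(F\diamond H)_\rho-F_\rho H_\rho\|^0$ vanishes faster than any power of $\rho$. \qed

\medskip
A \emph{field} is a tempered orbit $F$ centered at $0$. Its translate $F(x)$, defined by $F(x)_\rho(X)=F_\rho(X(x+\cdot))$, is an orbit centered at $x$ with the same norms.

\begin{Lemma}\label{translate}
If $\|F_\rho\|\le M\rho^{-N}$ for $\rho\le1$, then $\|F(v)_\rho-F_\rho\|\le KM|v|\rho^{-N-1}$ for $\rho\le1$, with center $\{0,v\}$. The functions $x\mapsto F(x)_\rho(X)$ are smooth, and their derivatives are given by translates of fields.
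\end{Lemma}

\noindent{\bf Proof:}
The bound is trivial for $\rho\le L|v|$. Let $|v|\le R=L\rho\le1$. Letting $n\to\infty$ in Lemma~\ref{orbit} gives $\osc_\delta F_\rho\le KM\rho^{-N}\delta$. For the solution started from $X$ at scale $R$, formula \eqref{SHE} lets us write $X_\rho=p_{\rho^2/2}*\widetilde X$, where
\[
\E|\widetilde X|_{R,0}^2\le K(1+|X|_{R,0}^2)\le KW_{R,0}(X).
\]
Therefore $|X_\rho(v+\cdot)-X_\rho|_{\rho,0}\le K|v|\rho^{-1}|\widetilde X|_{R,0}$. With \eqref{W} this gives $\|F(v)_R-F_R\|^0\le KM|v|R^{-N-1}$. Lemma~\ref{orbit}, started at a scale comparable to $|v|$, gives the stated bound.

Let $e$ be a coordinate vector. By this bound and Proposition~\ref{compact}, the orbits $(F(te)-F)/t$ converge at every scale to a field $F'$, along some sequence $t\to0$. The function $x\mapsto F(x)_\rho(X)$ is locally Lipschitz, and its difference quotients converge along this sequence to the continuous function $F'(x)_\rho(X)$. So the latter is its partial derivative. Iterate. \qed

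\medskip
Correlations of fields are thus smooth on ${\rm Conf}_n$, since the limits defining them are locally uniform, together with those for all derivatives. For the same reason $v\mapsto(F(v)\diamond H)_\rho(X)$ is smooth for $v\ne0$, with derivatives locally bounded in $\fB_{\rho,0}$. By Taylor's formula, it is smooth as a $\fB_{\rho,0}$-valued function.

\section{Proof of the main theorem}\label{proof}

\subsection{The spin correlations}

By \eqref{lip} and \eqref{mart}, $\phi(x)_\rho(X)=\rho^{-[\phi]}m_\rho(X)(x)$ is an orbit centered at $x$, where $x\in a\Z^d$ for a lattice system. It satisfies
\begin{equation}\label{spin}
\|\phi(x)_\rho\|\le K\rho^{-[\phi]}\qquad\text{at all scales}.
\end{equation}
Sums of spins plus or minus their product are increasing functions. So FKG and \eqref{dss} give, for distinct sites,
\[
\Big|\Big\langle\prod_i\sigma_{u_i}\Big\rangle_{\rho,X}-\prod_i\langle\sigma_{u_i}\rangle_{\rho,X}\Big|\le\sum_{i<j}G_\rho(u_i-u_j).
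\]
Let $s$ be the scale in $[a,La)$ and round the points $x_i$ to $a\Z^d$. By Lemma~\ref{posterior} and \eqref{exp}, $S^a_n=\E\prod_i\phi(x_i)_s(X_s)+o(1)$ as $a\to0$, locally uniformly on ${\rm Conf}_n$. By Proposition~\ref{factor}, replacing $s$ by a fixed small scale $\rho$ costs $O(\rho)$, uniformly in the system. At a fixed scale, the expectation is jointly continuous in the system and the points, by \S\ref{systems} and the moment bounds.

It follows that if $m^a\to m$ along a sequence, then $S^a$ converges to
\[
\pi(m)=\big(\langle\phi(x_1)\cdots\phi(x_n)\rangle\big)_{n\ge0}.
\]
Moreover $\pi:\Omega\to\mathcal L$ is continuous, onto, and commutes with dilations. For large $k$, Proposition~\ref{trunc} and \eqref{IR} give $\sum_{\rho/k\le|u|\le k\rho}G(u)\ge c\rho^\alpha$ for $\rho\ge k$. Hence $S_2\not\equiv0$. This proves Part (1).

\subsection{The dimension spectrum}

Let $\nu$ be ergodic. The invariant measures on $\Omega$ which project to $\nu$ form a nonempty compact face, so one of them, say $\mu$, is ergodic. It is ergodic for $\theta=\theta_L$ for all but countably many $L$~\cite{PS}. We choose $L$ accordingly.

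Dilation identifies each $\fB_{\rho,0}$ isometrically with $\fB_{1,0}$. For the system $m$, this turns $T_{1,L}$ into an operator $\cT_m$ on $\fB_{1,0}$, and $T_{L^j,L^k}$ into $\cT_{\theta^{k-1}m}\cdots\cT_{\theta^jm}$. Let $\fB$ be the closed span of the ranges of all the $\cT_m$. By Proposition~\ref{compact}, $\fB$ is separable and each $\cT_m$ is compact. The map $m\mapsto\cT_mF(X)$ is continuous by \S\ref{systems} and \eqref{W}. Relative compactness makes $m\mapsto\cT_mF$ norm continuous. The top Lyapunov exponent is $0$, by Lemma~\ref{orbit} and $\cT_m1=1$.

We use the semi-invertible Oseledets theorem of Gonz\'alez-Tokman and Quas~\cite[Theorem A and \S2]{GQ} in the following special case. Consider a bounded, strongly measurable cocycle of compact operators on a separable Banach space $\fB$, over an invertible ergodic map of a Lebesgue space, with finite top exponent. Then there are exponents $\lambda_1>\lambda_2>\cdots$, finite in number or tending to $-\infty$. Almost surely, for each $j$, there is a measurable splitting into closed subspaces
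\[
\fB=Y_1(m)\oplus\cdots\oplus Y_j(m)\oplus V_j(m),\qquad V_{j-1}=Y_j\oplus V_j,\qquad\dim Y_j<\infty .
\]
One has $\cT_mY_j(m)=Y_j(\theta m)$ and $\cT_mV_j(m)\subset V_j(\theta m)$. Nonzero vectors of $Y_j$ have exponential growth rate $\lambda_j$. Vectors of $V_j$ have rate at most $\lambda_{j+1}$, which is $-\infty$ if the list has ended.

On $Y_j$ the cocycle is invertible. The logarithm of its volume distortion is bounded above and has a finite ergodic average, so it is integrable. The logarithm of the norm of the inverse is then integrable too, and the classical two-sided Oseledets theorem applies. Hence each $F_1\in Y_j(m)$ extends to a field $F$ with
\begin{equation}\label{growth}
\|F_\rho\|=\rho^{-\delta_j+o(1)}\|F_1\|\qquad(\rho\to0\text{ or }\infty),\qquad\delta_j=-\lambda_j/\log L\ge0,
\end{equation}
uniformly on $Y_j(m)$. Choose a basis of each $Y_j(m)$. Call the resulting fields $\cO_A$, $A\in\mathcal A$, and give those from $Y_j$ the dimension $[A]=\delta_j$. The spectrum is gapped.

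Let $\Pi$ be any tempered orbit. Then $\Pi_\rho=T\Pi_{\rho/L}$ belongs to $\fB$ after dilation, whatever its center. We denote by $c_C(\Pi)$ its coefficient along $(\cO_C)_\rho$ in the splitting. By equivariance, it does not depend on $\rho$.

\begin{Proposition}\label{expand}
The following holds for $\mu$-almost every $m$. Let $0\le\Delta<\Delta'\le N$, with no dimension in $(\Delta,\Delta']$. Let $\ell\le1$ be a scale, and let $P\ni0$ lie within distance $k\ell$ of $0$. If $\Pi$ is a tempered orbit centered at $P$ with $\|\Pi_\rho\|\le(\ell/\rho)^N$ for $\rho\le\ell$, then for all $\epsilon>0$, $[C]\le\Delta$ and $\rho\le1$,
\[
|c_C(\Pi)|\le K\ell^{[C]-\epsilon},\qquad
\Big\|\Big(\Pi-\sum_{[C]\le\Delta}c_C(\Pi)\cO_C\Big)_\rho\Big\|\le K\ell^{-\epsilon}\max\big\{(\ell/\rho)^{\Delta'},(\ell/\rho)^N\big\}.
\]
The constant depends on $m,\Delta,\Delta',N,k,|P|,\epsilon$, but not on $\ell$, $\rho$ or $\Pi$.
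\end{Proposition}

\noindent{\bf Proof:}
Let $Q_1,\dots,Q_j$ be the projections onto the spaces $Y_i$ with $\delta_i\le\Delta$. By the uniform boundedness principle, the measurable function
\[
\Theta(m)=\max_{i\le j}\|Q_i\|+\sup_{n\ge0}L^{n\Delta'}\big\|\cT_{\theta^{n-1}m}\cdots\cT_m(1-Q_1-\cdots-Q_j)\big\|
\]
is almost surely finite. It increases with $\Delta'$, so countably many such functions suffice. The backward orbit of a typical $m$ visits some set $\{\Theta\le K\}$ with positive density. Ratios of successive visit times therefore tend to $1$. So for every $\ell\le1$ there is a scale $\ell'$ with
\[
\ell\le\ell'\le K_\epsilon\ell^{1-\epsilon},\qquad\Theta(\theta_{\ell'}m)\le K .
\]
By Lemma~\ref{orbit}, $\Pi_\rho$ is uniformly bounded in $\fB_{\rho,0}$ for $\rho\ge\ell$. Decompose it at scale $\ell'$. With \eqref{growth} we get $|c_C(\Pi)|\le K(\ell')^{[C]-\epsilon}$, and the remainder has norm at most $K(\ell'/\rho)^{\Delta'}$ for $\rho\ge\ell'$. For $\rho<\ell'$, bound $\Pi_\rho$ and each subtracted term separately. The former is at most $K\max\{1,(\ell/\rho)^N\}$, and the latter at most $K(\ell')^{[C]-\epsilon}\rho^{-[C]-\epsilon}$. Since $\ell'/\ell\le K\ell^{-\epsilon}$, the claims follow after renaming $\epsilon$. \qed

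\medskip
By \eqref{spin}, the proposition applies to a constant multiple of $\ell^{[\phi]}\phi(0)$, with $\Delta=[\phi]$. Letting $\ell\to0$ shows that $\phi(0)$ is a combination of the $\cO_C$ with $[C]\le[\phi]$. Its decay \eqref{spin} as $\rho\to\infty$ rules out $[C]<[\phi]$. It is nonzero by Part (1), so we may take it as a basis field $\cO_\phi$ of dimension $(d-\alpha)/2$. In the same way we take $\cO_\one=1$.

\subsection{The OPE structure and the EFNNB}

The pointwise correlations are those of the orbits $\cO_A(x)$. They are smooth, symmetric and translation invariant. Fix a smooth cutoff $\vartheta$ equal to $1$ for $|v|\le1$ and to $0$ for $|v|\ge2$, and define
\[
\cC_{AB}^C(v)=\vartheta(v)\,c_C\big(\cO_A(v)\diamond\cO_B\big).
\]
This is smooth by the remark after Lemma~\ref{translate}. Let $\ell$ be the largest scale not exceeding $\min\{1,|v|\}$. By \eqref{growth} and Lemma~\ref{product}, for large $N$,
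\begin{equation}\label{pair}
\|(\cO_A(v)\diamond\cO_B)_\rho\|\le K\ell^{-[A]-[B]-2\epsilon}(\ell/\rho)^N\qquad(\rho\le\ell).
\end{equation}
Proposition~\ref{expand} gives the bound on $\cC_{AB}^C$ required in \S\ref{defs}.

It remains to prove \eqref{EFNNB}. By Lemma~\ref{product}, its $i$-th factor may be replaced by a single tempered orbit $F^i$, centered at $P_i=\{x_i,y_i\}$, or at $\{x_i\}$ if $i\in I_3$. Let $\rho_i$ be the largest scale not exceeding $r_i/3$. Then $\dist(P_i,P_j)\ge|x_i-x_j|/3\ge\rho_i$, and $\ell_i\le r_i\le3L\rho_i$. We check that $\|F^i_\rho\|\le KM_i(\rho_i/\rho)^N$ for $\rho\le\rho_i$, with $N$ large and $M_i$ as follows.

\smallskip
\noindent{\bf Case $i\in I_3$.} By \eqref{growth} we may take $M_i=r_i^{-[B_i]-\epsilon}$.

\smallskip
\noindent{\bf Case $i\in I_2$.} By Lemma~\ref{translate} we may take
\[
M_i=\ell_i\,r_i^{-[B_i]-1-\epsilon}\le\ell_i^{\,\gamma}\,r_i^{-[B_i]-\gamma-\epsilon}.
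\]

\noindent{\bf Case $i\in I_1$.} If $|y_i-x_i|>1$, then $\ell_i=r_i=1$, and we take $M_i=1$ by \eqref{pair} and \eqref{growth}. Otherwise, choose $\epsilon$ so small that there is no dimension in $(\Delta_i,\Delta']$, where $\Delta'=\Delta_i+\gamma+3\epsilon$. By \eqref{pair} and Proposition~\ref{expand} we may take
\[
M_i=\ell_i^{-[A_i]-[B_i]-3\epsilon}(\ell_i/r_i)^{\Delta'}=\ell_i^{\,\Delta_i+\gamma-[A_i]-[B_i]}\,r_i^{-\Delta_i-\gamma-3\epsilon}.
\]

Proposition~\ref{factor} bounds the correlation by $K\prod_iM_i$, which is \eqref{EFNNB} after renaming $\epsilon$. All this holds on a set of full $\mu$-measure, which we may take $\sigma$-compact. Its image under $\pi$ has full $\nu$-measure. This proves Part (2), and Part (3) is the case of a Dirac mass. \qed

\section{Two applications}\label{apps}

\subsection{Composite fields as random distributions}

We prove Corollary~\ref{incarnation}. For $[A]<d/2$ and a Schwartz function $f$, the variables
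\[
\cO_{A,s}(f)=\int dx\ f(x)\,\cO_A(x)_s(X_s)
\]
form a martingale as the scale $s\le1$ decreases. Apply Proposition~\ref{factor}, with $\rho_i$ the largest scale not exceeding $\max\{s,r_i\}$. It gives
\[
\Big|\E\prod_i\cO_{A_i}(x_i)_s(X_s)\Big|\le K\prod_ir_i^{-[A_i]-\epsilon}
\]
uniformly in $s$. When all $[A_i]+\epsilon<d/2$, the right side is integrable against Schwartz functions, with a bound by a Schwartz seminorm~\cite[\S2.2]{Ab}. The martingales therefore converge almost surely and in every $L^p$, and dominated convergence identifies the joint moments of the limits. Each limit is linear and $L^2$-continuous in $f$. By nuclearity of Schwartz space, it has a version with values in $\mathcal S'(\R^d)$. \qed

\subsection{The spectrum of a conformal limit}

We prove Corollary~\ref{conformal}, after recalling radial quantization. Let $\mathcal V$ be the real span of the monomials $\phi(x_1)\cdots\phi(x_n)$ at distinct points with $0<|x_i|<1$. Let $\psi^*$ be obtained from $\psi\in\mathcal V$ by replacing each $\phi(x)$ by $|x|^{-2[\phi]}\phi(x/|x|^2)$. The model is reflection positive~\cite{FILS}, and a M\"obius map conjugates a reflection to the inversion. So the form $(\psi,\psi')=\langle\psi^*\psi'\rangle$ is nonnegative and defines a Hilbert space. The substitutions $\phi(x)\mapsto\lambda^{[\phi]}\phi(\lambda x)$, $\lambda\le1$, form a weakly continuous symmetric semigroup on $\mathcal V$. By \eqref{EFNNB}, its matrix elements are $O(\lambda^{-\epsilon})$ for all $\epsilon>0$. Iterating the Cauchy--Schwarz inequality shows that it is contractive. It is thus of the form $\lambda^D$, with $D\ge0$ self-adjoint.

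Since $S$ is self-similar, the construction of \S\ref{proof} applies to it. Fix $\Delta<\Delta'$ as in Proposition~\ref{expand}, and $\psi\in\mathcal V$. By repeated use of Lemma~\ref{product}, $\lambda^D\psi$ is represented in correlations by a single orbit $\Pi^\lambda$. Up to a constant factor, this orbit satisfies the hypotheses of Proposition~\ref{expand} with $\ell$ comparable to $\lambda$. Proposition~\ref{factor} then gives
\[
(\psi,\lambda^D\psi)=\sum_{[C]\le\Delta}c_C(\Pi^\lambda)\,\langle\psi^*\cO_C(0)\rangle+O(\lambda^{\Delta'-\epsilon}).
\]
If the finitely many linear forms $\langle\psi^*\cO_C(0)\rangle$ vanish, the right side is $o(\lambda^\Delta)$, so the spectral measure of $\psi$ has no mass in $[0,\Delta]$. As $\mathcal V$ is dense,
\[
\operatorname{rank}\one_{[0,\Delta]}(D)\le\#\{C\in\mathcal A:[C]\le\Delta\}<\infty .
\]
This proves the corollary. In particular, each state $\phi(x_1)\cdots\phi(x_n)$ is the norm convergent sum of its components in the finite-dimensional eigenspaces of $D$. \qed

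\end{document}
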